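# A Degenerate Abelian Surface and the Mapping Class Group of Genus Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer Polishchuk's question on spherical objects and their orbits for the two-dimensional analogue of the nodal cubic. This is the surface $X$ obtained from the sextic del Pezzo surface by gluing the opposite sides of its hexagon. The group of autoequivalences of $D^b(X)$ is an extension of the mapping class group of the closed surface of genus two by $\mathbb Z\times(\mathbb C^*)^4$. It acts transitively on point objects. On the Calabi–Yau threefold smoothing $X$, the spherical objects correspond to separating simple closed curves, and their twists generate the Torelli group. We also find all relative autoequivalences of the resolved fibre square of an elliptic surface with irreducible nodal fibres.

## 1. Introduction

Let $\mathcal E$ be the Tate curve over $R=\mathbb C[[t]]$. It is regular, and its closed fibre is the nodal cubic. The threefold $\mathcal Y=\mathcal E\times_R\mathcal E$ has one ordinary double point. Blowing up the diagonal gives a small resolution $\mathcal X$ with trivial canonical bundle. Its closed fibre $X$ is an irreducible surface with normal crossings.

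*Our aim* is to describe all autoequivalences of $D^b(X)$ and of $D^b(\mathcal X)$ over $R$, together with the following two kinds of objects.

- An object $E\in D^b(\mathcal X)$ is *spherical* if $\operatorname{Hom}^*(E,E)=\mathbb C\oplus\mathbb C[-3]$. It is then supported on $X$.
- A perfect complex $E$ on $X$ is a *point object* if $\operatorname{Hom}^*(E,E)$ is an exterior algebra on two generators of degree one.

On a curve of genus one, point objects and 1-spherical objects are the same thing. The following is known about problems of this type.

1. Burban and Drozd [BD] classified the indecomposable complexes on cycles of projective lines. Their paper ends with the question of Polishchuk [Po]: find the spherical objects and their orbits under autoequivalences. Burban and Kreußler [BK] answered it for irreducible curves, and Opper [Op] for all cycles. The groups that occur are extensions of mapping class groups of punctured tori (see also [Si]).
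2. For a smooth abelian variety the autoequivalences were found by Orlov [Or]. For the generic fibre of $\mathcal X$ the discrete part, modulo shifts, is $\mathrm{Sp}_4(\mathbb Z)$.
3. On threefolds, spherical objects supported on flopping curves were classified in various settings by Hara–Wemyss [HW], Keating–Smith [KS] and Shimpi [Sh].

The objects we meet can have two-dimensional support. For example, the direct image of the structure sheaf of the normalization of $X$ is spherical on $\mathcal X$. Nevertheless a complete answer exists. Let $\Sigma$ be the closed oriented surface of genus two and $\operatorname{Mod}(\Sigma)$ its mapping class group. Write $\operatorname{Aut}_R$ for the group of invertible Fourier–Mukai kernels on $\mathcal X\times_R\mathcal X$.

**Theorem 1.1.** *There are exact sequences*
$$1\to\mathbb Z\times(\mathbb C^*)^4\to\operatorname{Aut}D^b(X)\to\operatorname{Mod}(\Sigma)\to1,$$
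$$1\to\mathbb Z\times(R^*)^4\to\operatorname{Aut}_RD^b(\mathcal X)\to\operatorname{Mod}(\Sigma)\to1.$$
*The kernels consist of shifts, translations and line bundles of degree zero.*

**Theorem 1.2.** *The spherical objects of $D^b(\mathcal X)$ form one orbit. Up to shift they correspond bijectively to the isotopy classes of essential separating simple closed curves on $\Sigma$, and spherical twists correspond to Dehn twists. The spherical twists generate the kernel of restriction to the generic fibre. This kernel is isomorphic to the Torelli group of $\Sigma$, so it is free of infinite rank.*

**Theorem 1.3.** *Every point object on $X$ is the image of the structure sheaf of a smooth point under an autoequivalence.*

Corollary 5.1 gives the consequence for smooth projective threefolds, including the banana Calabi–Yau threefold studied by Bryan [Br].

Mirror symmetry suggests the genus two surface. Singular loci of the same shape as that of $X$ occur in the mirrors of genus two curves [Se, Ca, LU], and autoequivalences of the Fukaya category of $\Sigma$ are studied in [AS, WZ]. In that picture the Fukaya category corresponds only to the quotient of $D^b(X)$ by the perfect complexes. We use none of these results.

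The idea of the proof is to lift a complex to an infinite cyclic cover of $X$, where it is orthogonal to its translates. Its highest and lowest parts are then orthogonal complexes on a cycle of two projective lines. The classification of complexes on that curve gives an autoequivalence which makes the lift narrower. This imitates the surgery of curves in the complex of cycles [BBM, HM].

## 2. Main construction

All functors are derived. A line bundle also denotes the functor of tensoring with it. We write $D_Z$ for the subcategory of $D^b(\mathcal X)$ supported on $Z$. Objects $A,B$ are *orthogonal* if $\operatorname{Hom}^*(A,B)=0$.

Put $K=\mathbb C((t))$, and write the generic fibre of $\mathcal X$ as
$$\mathcal A=\{x_1+x_2+x_3=0\}\subset\mathcal E_K^3.$$
Then $\mathcal X$ is Mumford's degeneration [Mu] for the plane $\{r_1+r_2+r_3=0\}$, its integral lattice $\Lambda$, and the triangulation by the lines $r_i\in\mathbb Z$. The toric charts give the following description, in which $\{i,j,k\}=\{1,2,3\}$.

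- The singular locus of $X$ consists of three $(-1,-1)$-curves $C_1,C_2,C_3$, the *edges*. Each joins the two triple points, the *black vertex* $v$ and the *white vertex* $w$. The torus $\mathbb T=(\mathbb C^*)^2$ acts on $X$. Its orbits, the *strata*, are the vertices, the open edges and one open hexagonal *face*.
- The coordinates $x_i$ extend to flat genus one fibrations $p_i:\mathcal X\to\mathcal E$. The fibre of $p_i$ over the node is the cycle $F_i=C_j\cup C_k$, and all other fibres are integral. The resolution $f=(p_1,p_2):\mathcal X\to\mathcal Y$ contracts $C_3$.
- The divisor $D_j=p_j^{-1}(0)$ is a section of $p_i$. The line bundle $L_j=\mathcal O(D_j)$ has degree one on $C_j$ and degree zero on the other edges.
- We have $\operatorname{Aut}X=\mathbb T\rtimes(S_3\times\{\pm1\})$ and $\operatorname{Pic}X=\operatorname{Pic}^0X\times\langle L_1,L_2,L_3\rangle$, where $\operatorname{Pic}^0X=\operatorname{Hom}(\Lambda,\mathbb C^*)$. All these automorphisms and line bundles extend to $\mathcal X$.

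The group $\Gamma_R=\mathcal A(K)\times\hat{\mathcal A}(K)=(R^*)^4$ acts on $D^b(\mathcal X)$. Its subgroup $\Gamma=(\mathbb C^*)^4$ restricts to $\mathbb T\times\operatorname{Pic}^0X$ on $X$.

Call an equivalence *standard* if it is a composite of a shift, an automorphism and a line bundle. A Fourier–Mukai equivalence is standard as soon as it sends every $\mathcal O_x$ to a shift of some $\mathcal O_{x'}$. Indeed, its kernel is then a flat family of sheaves of length one, up to shift. A standard functor on $\mathcal X$ is determined by its generic fibre.

Regard $\Sigma$ as the double of a pair of pants with oriented boundary $\alpha_1+\alpha_2+\alpha_3$. Let $\beta_i$ be the double of the seam joining $\alpha_j$ and $\alpha_k$. Let $\delta_0$ be the boundary of a regular neighbourhood of $\alpha_2\cup\beta_1$. We denote Dehn twists by $\tau$.

The functor
$$T_i=\operatorname{Cone}(p_i^*p_{i*}\to\mathrm{id})$$
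is an equivalence [HLS]. On each fibre of $p_i$ it is the twist along the structure sheaf. Put
$$N=\mathcal O_{C_3}(-1),\qquad \eta=L_2^2\,T_1L_2^2\,T_1.$$

**Lemma 2.1.**

1. *If a line bundle $M$ has degree one on $C_2$ and on $C_3$, then $T_1MT_1$ is standard. For $M=L_2L_3$ its automorphism exchanges $x_2$ and $x_3$.*
2. *For a geometric point $x\notin C_3$ we have $\eta(\mathcal O_x)=\mathcal O_{x'}[1]$, where $f(x')=(x_1,-x_2)$. Moreover $\eta(N)=N$ and $\eta(\mathcal O_{C_3})=\mathcal O_{C_3}(-2)[2]$.*

*Proof.* We compute on the fibre of $p_1$ through $x$, where $T_1\mathcal O_x=I_x[1]$. Take $M$ as in (1), or take $M=L_2^2$ and $x\notin C_3$. Then $I_x\otimes M$ has $h^0=1$ and $h^1=0$, and its section vanishes identically on no component. So $T_1(I_x\otimes M)=\mathcal O_{x'}$, where $x'$ is residual to $x$ in the pencil $|M|$.

Both $T_1$ and $L_2$ fix $N$. Finally, $T_1$, $L_2^2$, $T_1$ send $\mathcal O_{C_3}$ successively to $\mathcal O_{C_2}(-2)[1]$, $\mathcal O_{C_2}[1]$ and $\mathcal O_{C_3}(-2)[2]$. ∎

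The sheaves $\mathcal O_x$ with $x\in C_3$ are the cones of the non-zero maps $N\to\mathcal O_{C_3}$. Hence:

$(*)$ *An equivalence which fixes $N$ and $\mathcal O_{C_3}$ and permutes the $\mathcal O_x$ with $x\notin C_3$ is standard.*

**Theorem 2.2.** *The functors $L_i,T_i$ normalize $\Gamma_R$ and $\Gamma$. Modulo $\mathbb Z\times\Gamma_R$, the rule*
$$\rho(\tau_{\alpha_i})=L_i,\qquad \rho(\tau_{\beta_i})=T_i$$
*defines a homomorphism on $\operatorname{Mod}(\Sigma)$. The resulting action on the cocharacters of $\Gamma$ is the action on $H_1(\Sigma,\mathbb Z)$. The image of $\rho$ contains all standard functors, and $\rho(\tau_{\delta_0})$ is the spherical twist $T_N$.*

*Proof.* The claim on normalizers is clear for $L_i$, and $T_1$ commutes with translations. For $M\in\hat{\mathcal A}(K)$ the functor
$$T_1MT_1^{-1}=(T_1ML_2L_3T_1)(T_1L_2L_3T_1)^{-1}$$
is standard. It belongs to $\Gamma_R$ on the generic fibre [Or], and hence on $\mathcal X$.

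Write $\mathcal A\times\hat{\mathcal A}=\mathcal E_K\otimes(\Lambda\oplus\Lambda^*)$. Conjugation by $L_i$ is the transvection along $p_i\in\Lambda^*$. Conjugation by $T_i$ is the transvection along a generator of $\ker p_i\subset\Lambda$. These are the transvections along $\alpha_i$ and $\beta_i$ in $H_1(\Sigma)\cong\Lambda\oplus\Lambda^*$. A standard functor acting trivially on this lattice lies in $\mathbb Z\times\Gamma_R$. We write $\equiv$ for equality modulo this group.

Next we check the braid relations. We use that conjugating the twist along a functor $G$ by an equivalence $\Phi$ gives the twist along $\Phi G$ (see [AL]).

- The $L_i$ commute with each other, and $L_i$ commutes with $T_i$.
- Since $f_*\mathcal O=\mathcal O$, base change gives $T_1p_2^*=p_2^*T$, where $T$ is the twist along $\mathcal O$ on $\mathcal E/R$. Thus $T_1$ and $T_2$ commute.
- The functor $L_j$ is the twist along $s_*$, where $s$ is the section $D_j$ of $p_i$. As $L_jT_is_*=p_i^*[1]$, we get $L_jT_iL_j=T_iL_jT_i$.

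By the theorem of Birman and Hilden [FM, §5.1.3], $\operatorname{Mod}(\Sigma)$ is generated by the twists $t_1,\dots,t_5$ along the chain $\alpha_2,\beta_1,\alpha_3,\beta_2,\alpha_1$. The defining relations are the braid relations and
$$(t_1t_2t_3)^4=t_5^2,\qquad \iota^2=[\iota,t_1]=1,\qquad\text{where }\iota=t_5t_4t_3t_2t_1^2t_2t_3t_4t_5.$$

The functor $(L_2T_1L_3)^2=L_2(T_1L_2L_3T_1)L_3$ is standard. So the relation $(L_2T_1L_3)^4\equiv L_1^2$ follows from its validity on homology. The same holds with permuted indices.

The braid relations give $\eta=(L_2T_1)^3$. Put $\eta'=(L_1T_2)^3$. By Lemma 2.1 and $(*)$, the functor $\eta'^{-1}\eta$ is standard. It acts on homology by $-1$, so $\eta\equiv\eta'\nu$ with $\nu=[-1]^*$. Note that $\nu$ commutes with all generators. The word $\iota$ therefore becomes
$$L_2^{-2}\,L_1T_2L_3\,(L_1T_2)^3\,L_3T_2L_1\,\nu=L_2^{-2}(L_1T_2L_3)^4\,\nu\equiv\nu .$$
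The first equality uses only braid relations. Thus all defining relations hold.

The image of $\rho$ contains $\nu$, the $L_i$ and, by Lemma 2.1, two transpositions in $S_3$. So it contains every standard functor. The class $\tau_{\beta_1}\tau_{\alpha_2}\tau_{\alpha_3}\tau_{\beta_1}$ exchanges $\alpha_2$ and $\alpha_3$, and takes $\beta_2$ to $\beta_3$ up to twists along $\alpha_1,\alpha_2$. Hence $\rho(\tau_{\beta_3})$ is the conjugate of $T_3$ by some $L_1^kL_2^l$. The action on homology gives $k=l=0$.

Finally, $\rho(\tau_{\delta_0})=\eta^2$ by the chain relation. Both $\eta^2[-2]$ and $T_N$ fix $\mathcal O_x$ for $x\notin C_3$ and send $N$ to $N[-2]$. Both send $\mathcal O_{C_3}$ to an indecomposable object which is the fibre of a map $N^{\oplus2}\to\mathcal O_{C_3}(-2)[2]$. There is only one such object, because $\operatorname{Ext}^2(N,\mathcal O_{C_3}(-2))=\mathbb C^2$. Now $(*)$ gives $\eta^2\equiv T_N$. ∎

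All these functors restrict to $X$, compatibly with the direct image under $X\subset\mathcal X$.

## 3. Orthogonal complexes on a cycle of two lines

Let $F=F_1=C_2\cup C_3$, and let $S=\Sigma\setminus\alpha_1$, a torus with two punctures. We need the classification of [BD] in the geometric form given by Opper [Op], which rests on [BD2]. We write $i(\cdot,\cdot)$ for the geometric intersection number.

**Theorem 3.1** (see [Op]). *To each indecomposable perfect complex $P$ on $F$ there corresponds a homotopy class $\ell(P)$ of primitive non-peripheral closed curves on $S$, with the following properties.*

1. *$\ell(\mathcal O_F)=\beta_1$. For $j=2,3$, we have $\ell(P)=\alpha_j$ exactly when $P$ is supported at a smooth point of $F$ on $C_j$.*
2. *If $i(\ell(P),\ell(P'))\neq0$, then $\operatorname{Hom}^*(P,P')\ne0$. If this number is zero and the curves are different, then $\operatorname{Hom}^*(P,P')=0$.*
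3. *The restrictions of $T_1,L_2,L_3$ act on curves as $\tau_{\beta_1},\tau_{\alpha_2},\tau_{\alpha_3}$.*

Put
$$H=\langle T_1,L_2,L_3\rangle,\qquad H'=\langle L_3,\eta\rangle\subset H.$$
The twists in (3) generate the pure mapping class group of $S$. Hence $H$ has two orbits of essential simple closed curves on $S$, those of $\alpha_2$ and of $\delta_0$.

On the four-holed sphere $Q=S\setminus\alpha_2$, the element $\eta$ acts as the half twist along $\delta_0$. So $H'$ acts on the slopes of simple curves in $Q$ through the congruence subgroup $\Gamma_0(2)$. It has two orbits, those of $\alpha_3$ and of $\delta_0$.

Call $A\in D_F$ *null* if it is supported on $C_3$ and $f_*A=0$.

**Lemma 3.2.** *Let $A,B\in D_F$ be non-zero.*

1. *Suppose that $A,B$ are orthogonal and that no element of $H$ makes either of them null. Then there is $\Psi\in H$ such that neither $\operatorname{supp}\Psi A$ nor $\operatorname{supp}\Psi B$ contains $C_2$.*
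2. *Suppose that $A,B$ are orthogonal and supported on $C_3$, and that no element of $H'$ makes either of them null. Then there is $\Psi\in H'$ such that $\Psi A$ and $\Psi B$ have finite supports.*
3. *Suppose that $A$ is supported at a vertex and that $\Psi A$ has finite support, where $\Psi\in H$. Then the corresponding product of Dehn twists preserves $\{\alpha_2,\alpha_3\}$.*

*Proof.* Since $\mathcal X$ is regular, $A|_F$ is perfect. It has the same support as $A$. By base change along $p_1$, restriction to $F$ commutes with $H$ and preserves orthogonality. By the *curves of $A$* we mean those of the summands of $A|_F$.

The curve $\delta_0$ cuts $S$ into a one-holed torus and a twice punctured disc. Suppose that all curves of $A$ can be moved into the disc. Then $A|_F$ is orthogonal to $\mathcal O_F$ and to the smooth points on $C_2$. So $A$ is supported on $C_3$, and $p_{1*}A=0$ by Nakayama's lemma. Hence $A$ is null.

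(1) The curves of $A$ do not fill $S$, because those of $B$ avoid them. Take an essential boundary curve $\delta$ of the subsurface which they fill. It is simple and avoids all curves of $A$ and of $B$.

If $\delta$ separates, move it to $\delta_0$. Neither object is null, so each has a non-peripheral curve in the one-holed torus. The same argument in that torus gives a non-separating $\delta$.

So we may move $\delta$ to $\alpha_2$. Then both objects are orthogonal to a general point of $C_2$.

(2) All curves are now non-peripheral in $Q$, and we choose $\delta$ in $Q$ in the same way. Suppose it can be moved to $\delta_0$. Then each object has a non-peripheral curve in the pair of pants between $\delta_0$ and $\alpha_2$. Any two such curves intersect, a contradiction. So $\delta$ can be moved to $\alpha_3$. After this the supports contain neither $C_2$ nor $C_3$.

(3) A curve of $A$ avoids $\alpha_2,\alpha_3$ and differs from both. It therefore fills one of the two pairs of pants in $S\setminus(\alpha_2\cup\alpha_3)$. The only essential simple curves avoiding it are $\alpha_2$ and $\alpha_3$. But it also avoids their preimages under $\Psi$. ∎

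## 4. Reduction to the cycle of two lines

By a *brick* we mean an object with endomorphisms $\mathbb C$ and no negative self-extensions. For the inclusion $e:X\to\mathcal X$ there is a triangle $A[1]\to e^*e_*A\to A$. It shows that $e_*$ preserves bricks and orthogonality, and we usually omit $e_*$.

Bricks form an algebraic space with tangent spaces $\operatorname{Ext}^1(E,E)$ [Li]. The group $\Gamma$ acts algebraically on every infinitesimal neighbourhood of $X$. Hence the stabilizer of a brick $E$ in $\Gamma$ has Lie algebra $\ker(\operatorname{Lie}\Gamma\to\operatorname{Ext}^1(E,E))$.

### Covers and lifts

Orient the edges from $v$ to $w$. The first homology of the resulting graph is $\Lambda$. A vector $c\in\mathbb Z^3$ with $\gcd(c_1-c_3,c_2-c_3)=1$ is a cocycle on this graph, and it defines a surjection $\Lambda\to\mathbb Z$. This gives a one-parameter subgroup $\lambda_c\subset\operatorname{Pic}^0X$. It also gives an infinite cyclic étale cover $\pi:\mathfrak X_c\to\mathfrak X$ of the formal completion of $\mathcal X$ along $X$.

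Number the vertices of the cover $v_j,w_j$ $(j\in\mathbb Z)$, so that the lift of $C_i$ starting at $v_j$ ends at $w_{j+c_i}$. We call $j$ the *height*. The generator $\theta$ of the deck group raises heights by one.

A *lift* of $E\in D_X$ is a bounded complex $\tilde E$ on $\mathfrak X_c$, with coherent $t$-torsion cohomology and proper support, such that $\pi_*\tilde E\cong E$. For such complexes
$$\operatorname{Hom}^*(\pi_*A,\pi_*B)=\bigoplus_k\operatorname{Hom}^*(A,\theta^kB).\tag{1}$$
By (1), a lift of a brick is a brick and is unique up to $\theta$. In particular its support is connected. We call it *clean* if it is orthogonal to $\theta^k\tilde E$ for all $k\neq0$. Equivalently, $\pi_*$ maps $\operatorname{Hom}^*(\tilde E,\tilde E)$ onto $\operatorname{Hom}^*(E,E)$.

If an autoequivalence fixes a brick $E$, it induces a well-defined automorphism of the algebra $\operatorname{Hom}^*(E,E)$.

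**Lemma 4.1.** *Let $E$ be a brick in $D^b(X)$ or in $D_X$. If $\lambda_c$ fixes $E$, then $E$ has a lift. If moreover $\lambda_c$ acts trivially on $\operatorname{Hom}^*(E,E)$, the lift is clean.*

*Proof.* Let $M\in\lambda_c$ have order $m$, and let $\pi_m$ be the associated cover $\mathfrak X_c/\theta^m\to\mathfrak X$. An isomorphism $z:E\to E\otimes M$, suitably scaled, gives
$$\operatorname{End}(\pi_m^*E)=\mathbb C[z]/(z^m-1).$$
So $\pi_m^*E$ is the sum of the $m$ translates of an indecomposable object $E_m$. The Krull–Schmidt theorem gives $\pi_{m*}E_m\cong E$. If $M$ acts trivially on $\operatorname{Hom}^*(E,E)$, then $z$ is central in $\operatorname{Hom}^*(\pi_m^*E,\pi_m^*E)$. In that case the translates are mutually orthogonal.

Each component of $\operatorname{supp}E_m$ lies over an associated subvariety of a cohomology sheaf of $E$. The number of components is bounded by the multiplicities of these subvarieties, independently of $m$. The normalization of each of these finitely many subvarieties lifts to $\mathfrak X_c$. Thus for large $m$ the connected set $\operatorname{supp}E_m$ does not wind around the cyclic cover. It lifts isomorphically to $\mathfrak X_c$, and $E_m$ lifts with it. ∎

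Suppose that the support of $\tilde E$ contains a vertex. The *top* and the *bottom* of $\tilde E$ are the greatest and the least height of such a vertex. Their difference is the *width* $W$. We call $\tilde E$ *separated* if its support has exactly one top vertex and exactly one bottom vertex, and these have different colours.

A *slide* replaces $c$ by $c\pm(1,1,1)$. It keeps the cover and the lift, and changes the heights of all white vertices by $\pm1$. The definitions give:

$(**)$ *If $\tilde E$ is separated, one slide lowers $W$ by one. The other raises $W$ by one and keeps $\tilde E$ separated. If both colours occur at the top and at the bottom, then either slide raises $W$ by one and makes $\tilde E$ separated.*

### Moves

The *level* $Z_j$ is the union of $v_j$, $w_j$ and the edges joining them. If no $c_i$ vanishes, the levels are finite. Up to a permutation of indices, two cases remain.

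| condition on $c$ | $q:\mathcal X\to Y$ | special fibre $Z$ of $q$ | group of *moves* |
|---|---|---|---|
| $c_3=0$, $c_1c_2\ne0$ | $f:\mathcal X\to\mathcal Y$ | $C_3$ | $H'$ |
| $c_2=c_3=0$ | $p_1:\mathcal X\to\mathcal E$ | $F$ | $H$ |

In both cases $\mathfrak X_c$ is pulled back from a cover $\mathfrak Y_c$ of the completion of $Y$. The level $Z_j\cong Z$ is the fibre over a point $y_j$. Let $\kappa_j$ be a Koszul complex with support $\{y_j\}$. The *piece* of $\tilde E$ at level $j$ is
$$A_j=\pi_*(\tilde E\otimes q^*\kappa_j)\in D_Z.$$
Its support is $\operatorname{supp}\tilde E\cap Z_j$. For $U\in D_Z$ let $U_j$ be its lift to $Z_j$. Nakayama's lemma gives
$$\operatorname{Hom}^*(U,A_j)=0\iff\operatorname{Hom}^*(U_j,\tilde E)=0.\tag{2}$$

**Lemma 4.2.** *A move $\Psi$ takes a lift of $E$ to a lift of $\Psi E$ on a cover $\mathfrak X_{c'}$, and it takes clean lifts to clean lifts. Here $\sum c'_i\alpha_i$ is the image of $\sum c_i\alpha_i$ under the corresponding mapping class. The new piece $A'_j$ is orthogonal to the same objects of $D_Z$ as $\Psi A_j$. In particular they have the same support, and one is null exactly when the other is.*

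*Proof.* The kernel of $\Psi$ is supported on $\{q(x')=\varepsilon q(x)\}$ for an automorphism $\varepsilon$ of $Y$. In the second row of the table $\varepsilon=\mathrm{id}$ and $c'=c$. The same holds for $L_3$ in the first row. For $\eta^{\pm1}$ in the first row, Lemma 2.1 gives $\varepsilon=(x_1,-x_2)$, and we take $c'=(c_1,-c_2,0)$. This agrees with the mapping class, which reverses $\alpha_2$.

Lift $\varepsilon$ to an isomorphism $\mathfrak Y_c\to\mathfrak Y_{c'}$ sending $y_j$ to $y_j$. The pullback of the kernel is supported on the disjoint closed sets $\{q(x')=\theta^k\varepsilon q(x)\}$. Its summand with $k=0$ defines a functor $\tilde\Psi$ with $\pi_*\tilde\Psi=\Psi\pi_*$. This proves the assertions on lifts and clean lifts.

We have $\tilde\Psi U_j\cong(\Psi U)_j$. By (1), $\tilde\Psi$ is faithful, so
$$\dim\operatorname{Hom}^*(U_j,\tilde E)\le\dim\operatorname{Hom}^*((\Psi U)_j,\tilde\Psi\tilde E).$$
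By (1) again, the two sides have the same sum over $j$. Hence they are equal for each $j$, and (2) gives the assertion on pieces. Supports are detected by the objects $\mathcal O_x$. The condition $f_*=0$ is detected by the pullback of a Koszul complex at the node of $\mathcal Y$. ∎

Let $E$ be a $\Gamma$-invariant brick. The associated subvarieties of its cohomology sheaves are $\mathbb T$-invariant. So the support of a lift is a union of closed strata. Moves preserve $\Gamma$-invariance, and by Lemma 4.2 they preserve the top and the bottom.

**Theorem 4.3.** *Let $\tilde E$ be a clean lift of a $\Gamma$-invariant brick, with $W>0$. If no $c_i$ vanishes, then $\tilde E$ is separated. Otherwise it becomes separated after a move.*

*Proof.* The complexes $\tilde E$ and $\theta^W\tilde E$ are orthogonal. Their supports meet only in the top level of $\tilde E$. If this level is finite, orthogonality forces the supports to be disjoint. This means that $\tilde E$ is separated.

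In the other cases the complex $q_*\mathcal Hom(\tilde E,\theta^W\tilde E)$ is supported at one point and has no global cohomology. So it vanishes. By the projection formula, the top piece $A$ and the bottom piece $B$ are orthogonal.

Suppose that a move $\Psi$ makes $A$ or $B$ null. By Lemma 4.2, $f_*\tilde\Psi\tilde E$ vanishes near the image of a lift of $C_3$ which meets the support of $\tilde\Psi\tilde E$. Since $f$ is an isomorphism outside the lifts of $C_3$, the whole connected support lies in that edge. This contradicts $W>0$.

In the second row of the table, apply Lemma 3.2(1). The supports of the pieces are unions of strata, so afterwards both lie in $C_3$. Now, in either row, Lemma 3.2(2) makes both supports finite. They are non-empty and consist of vertices, and they are disjoint by orthogonality. So the lift is separated. ∎

**Corollary 4.4.** *Let $E$ be a $\Gamma$-invariant brick with a clean lift of width $W$. A sequence of moves, alternating with $W$ slides, takes it to an object with a lift of width zero. This object is supported on one of the cycles $F_i$.*

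*Proof.* Use Theorem 4.3 and $(**)$ repeatedly. A lift of width zero lies in one level. ∎

## 5. Description of the autoequivalences and spherical objects

Every autoequivalence $\Phi$ of $D^b(X)$ has a Fourier–Mukai kernel [LO]. It normalizes $\Gamma$, by the following argument of Rouquier [Ro]. The kernels of $\Phi\gamma\Phi^{-1}$ form an algebraic family over $\Gamma$, whose member at $1$ is the diagonal. Being standard is an open condition, and a neighbourhood of $1$ generates $\Gamma$. So the family defines an algebraic homomorphism from $\Gamma$ to the identity component of $\operatorname{Aut}X\ltimes\operatorname{Pic}X$, which is $\Gamma$.

Thus Theorem 2.2 gives a homomorphism
$$\rho_X:\operatorname{Mod}(\Sigma)\to\operatorname{Aut}D^b(X)/(\mathbb Z\times\Gamma).$$

### Proof of Theorem 1.1

**Surjectivity.** Let $\Phi\in\operatorname{Aut}D^b(X)$. We may compose it with functors from the image of $\rho_X$. The group $\mathrm{Sp}_4(\mathbb Z)$ is transitive on primitive vectors. So we may assume that $\Phi$ commutes with $\lambda_c$ for $c=(1,0,0)$.

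The brick $\mathcal O_v$ is $\Gamma$-invariant, and line bundles act trivially on its Ext algebra. Hence $E=\Phi\mathcal O_v$ is $\Gamma$-invariant and has a clean lift. By Corollary 4.4 we may assume that $\operatorname{supp}E\subset F$.

*Claim.* Let $Z$ be $F$ or $C_3$. If $\operatorname{supp}E$ is infinite and lies in $Z$, then $\operatorname{supp}\Phi\mathcal O_x\subset Z$ for some $x\ne v$.

Let $q$ be the map belonging to $Z$ in the table. For $x$ in some neighbourhood $U$ of $v$, the support of $\Phi\mathcal O_x$ lies over an affine neighbourhood of $q(Z)$. Being proper and connected, it lies in one fibre of $q$.

Take two points $y\neq y'$ of $\operatorname{supp}E$. The objects $\Phi^{-1}\mathcal O_y$ and $\Phi^{-1}\mathcal O_{y'}$ are orthogonal, and their supports are connected and contain $v$. Two non-zero complexes supported at the same point are never orthogonal. So one of these supports, say the first, contains a point $x\in U\setminus\{v\}$. Then $y\in\operatorname{supp}\Phi\mathcal O_x$, which proves the claim.

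No autoequivalence of $D^b(X)$ makes an object $\mathcal O_x$ null. Indeed, the cohomology sheaves of a null object are null, and so are direct sums of copies of $N$. A null brick is therefore a shift of $N$. But $N$ has no first self-extensions, while $\mathcal O_x$ has.

Suppose that $\operatorname{supp}E$ is infinite. The claim for $F$ and Lemma 3.2(1) allow us to assume that $\operatorname{supp}E\subset C_3$. The claim for $C_3$ and Lemma 3.2(2) then make $\operatorname{supp}E$ finite. A brick with finite support is a shifted point sheaf. Since $E$ is $\Gamma$-invariant, we may now assume that $\Phi\mathcal O_v=\mathcal O_v$.

The set of $x$ for which $\Phi\mathcal O_x$ is a point sheaf is open and $\mathbb T$-invariant. It contains $v$, so it contains $X\setminus\{w\}$. The same holds for $\Phi^{-1}$. If $y\ne w$ lies in the support of $\Phi\mathcal O_w$, it follows that $\Phi^{-1}\mathcal O_y=\mathcal O_w$. So $\Phi\mathcal O_w$ also has finite support. Hence $\Phi$ is standard, and it lies in the image of $\rho_X$.

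**Injectivity.** By a *cycle* on $\Sigma$ we mean an integral combination of disjoint oriented non-separating simple curves, up to isotopy. A *step* chooses a pants decomposition by three non-separating curves which contains the support of the cycle, and adds the boundary of one of the two pairs of pants.

Any two homologous non-separating simple curves are joined by a sequence of steps. This is the connectedness of the complex of cycles [BBM]. In genus two that complex is a graph, and the steps arise by subdividing its edges at the integral points.

Let $g\in\ker\rho_X$. It acts trivially on $H_1(\Sigma)$. Choose a shortest sequence of steps from $\alpha_1$ to $g\alpha_1$. We follow this sequence with lifts, starting from $c=(1,0,0)$ and the lift $\mathcal O_{v_0}$ of $\mathcal O_v$. At every stage, the product of the moves made so far carries the current cycle to $\sum c_i\alpha_i$.

Call a step a *turn* if its pants decomposition differs from the preceding one, the initial one being $\{\alpha_1,\alpha_2,\alpha_3\}$. A step which is not a turn is realized by a slide. At a turn some $c_i$ vanishes. By the description of $H$ and $H'$ in Section 3, a move carries the new decomposition to $\{\alpha_1,\alpha_2,\alpha_3\}$. We make this move and then the slide.

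Suppose there is a turn. Before the first turn the lift is a point sheaf. By Lemmas 3.2(3) and 4.2, after the move its support contains an edge of its level, and so both colours. By $(**)$, the slide gives a separated lift of width one.

We claim that every later step increases the width and leaves the lift separated.

- A step which is not a turn continues the previous slide, since our sequence is shortest. So $(**)$ applies.
- At a turn, the top and bottom pieces are each supported at one vertex. By Lemma 3.2(3), after the move each contains both vertices. So $(**)$ applies again.

Let $h$ be the mapping class of the product of all the moves. At the end $hg\alpha_1=\pm\alpha_i$, and only $c_i$ is non-zero. The final width is positive and the support is connected. Hence the support of $E=\rho(h)\mathcal O_v$ contains $C_i$.

On the other hand, $E$ is a shift of $\rho(hg)\mathcal O_v$, and $L_1$ fixes $\mathcal O_v$. Since $\tau_{\alpha_i}=(hg)\tau_{\alpha_1}(hg)^{-1}$, the object $L_i\otimes E$ is a shift of $E$. Restrict to $C_i\cong\mathbb P^1$. We obtain a sheaf of positive rank isomorphic to its twist by $\mathcal O(1)$, which is impossible.

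So there is no turn, and $g\alpha_1=\alpha_1$. The kernel is normal, so $g$ fixes all non-separating curves and is central. The centre of $\operatorname{Mod}(\Sigma)$ is generated by $\iota$, which acts on homology by $-1$. Hence $g=1$. This proves the first exact sequence.

**The threefold.** An element of $\operatorname{Aut}_RD^b(\mathcal X)$ restricts to an autoequivalence of $D^b(X)$. Suppose that this restriction lies in $\mathbb Z\times\Gamma$. Then the element is standard, because all closed points of $\mathcal X$ lie on $X$. It centralizes $\Gamma$, so it lies in $\mathbb Z\times\Gamma_R$. Together with Theorem 2.2 this gives the second sequence. ∎

### Proof of Theorem 1.2

Let $E$ be spherical. It is $\Gamma$-invariant because $\operatorname{Ext}^1(E,E)=0$. So it has a lift for every $c$. By Serre duality, $\operatorname{Hom}^*(\tilde E,\tilde E)$ is non-zero in degrees $0$ and $3$. Thus (1) shows that the lift is clean. By Corollary 4.4 we may assume that $E$ is supported on $F$.

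Now take $c=(k,0,1)$. Near $F$ the cover and its heights do not depend on $k$, so neither does the width $W$ of the lift. Choose $k>W$ and apply Corollary 4.4 again. Throughout the process $c_1\ne0$ and $c_2\ne c_3$. Therefore all moves can be taken in $H'$, or in the group obtained from it by exchanging the indices $2$ and $3$. Both groups lie in $H$, so the support stays in $F$. At the end it lies in a single edge, say $C_3$.

Keating and Smith [KS] proved that the spherical objects supported on a $(-1,-1)$-curve $C$ form one orbit. The group acting is generated by the shift, the twists along the sheaves $\mathcal O_C(k)$, and a line bundle of degree one on $C$. Hence $E$ lies in the orbit of $N$.

The image of $T_E$ in $\operatorname{Mod}(\Sigma)$ is therefore conjugate to $\tau_{\delta_0}$. It equals $\tau_\delta$ for a unique separating curve $\delta$, and every essential separating curve occurs.

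The stabilizer of $\delta_0$ is generated by the twists along $\alpha_2,\beta_1,\alpha_1,\beta_2$ and any class exchanging the two sides. The four corresponding functors fix $N$. The automorphism exchanging $x_1$ and $x_2$ also fixes $N$. Its mapping class commutes with $\tau_{\delta_0}$ and exchanges $\alpha_1$ and $\alpha_2$, so it exchanges the two sides. Finally, $\Gamma_R$ fixes $N$. Thus $\delta$ determines $E$ up to shift.

The kernel of restriction to the generic fibre meets $\mathbb Z\times\Gamma_R$ trivially and acts trivially on $H_1(\Sigma)$. So it embeds in the Torelli group. It contains all the twists $T_E$. By Mess [Me], the Torelli group of $\Sigma$ is free on infinitely many separating twists. This proves the remaining assertions. ∎

**Corollary 5.1.** *Let $\mathcal S\to B$ be a smooth projective elliptic surface with a section and with $n>0$ singular fibres, all of type $I_1$. Let $V$ be the blow-up of the diagonal in $\mathcal S\times_B\mathcal S$. Let $G_0$ be generated by the shift, the translations by sections, and the line bundles that are algebraically trivial on the generic fibre. Then*
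$$\operatorname{Aut}_BD^b(V)/G_0\;\cong\;\underbrace{\operatorname{Mod}(\Sigma)\times_{\mathrm{Sp}_4(\mathbb Z)}\dots\times_{\mathrm{Sp}_4(\mathbb Z)}\operatorname{Mod}(\Sigma)}_{n}.$$

*Proof.* Base change to the completed local ring at each critical value gives a copy of $\mathcal X$. So a relative autoequivalence has $n$ mapping classes. They act in the same way on homology, since this action is read off the generic fibre.

The functors $L_i,T_i$ exist on $V$ and give the diagonal subgroup. Twists along spherical objects in one fibre give the Torelli group of that factor. Hence the map to the fibre product is onto.

An element of its kernel sends point sheaves of the singular fibres to shifted point sheaves. On a smooth fibre it preserves the class of a point up to sign, so it is standard there by [Or]. Thus it is standard on $V$, and it lies in $G_0$. ∎

## 6. The question of Polishchuk in dimension two

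We now prove Theorem 1.3. The support of a point object need not be a union of strata, so the reduction requires two further lemmas.

**Lemma 6.1.** *Let $E$ be a point object.*

1. *$E$ is not supported on any $F_i$.*
2. *$E$ is fixed by a one-parameter subgroup of $\Gamma$, and it is orthogonal to $\gamma E$ for general $\gamma\in\Gamma$.*

*Proof.* (1) We extend $E$ along the infinitesimal neighbourhoods of $X$. The obstructions lie in $\operatorname{Ext}^2(E,E)$. By Serre duality, the trace maps this space isomorphically onto $H^2(\mathcal O_X)$. The trace of an obstruction is the obstruction for the determinant [HT, STV]. It vanishes, since $\operatorname{Pic}X$ and $H^1(\mathcal O_X)$ both lift to $\mathcal X$. So $E$ extends to a perfect complex $E_R$ on $\mathcal X$ [Li].

As $E$ is a brick, $\operatorname{End}E_R=R$. Hence the support of $E_R$ on the generic fibre is non-empty and geometrically connected. If $\operatorname{supp}E\subset F_i$, then $p_i(\operatorname{supp}E_R)$ is finite over $R$. It is therefore a section of $\mathcal E$ through the node. No such section exists, because $\mathcal E$ is regular.

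(2) The stabilizer has dimension at least $4-\dim\operatorname{Ext}^1(E,E)=2$. Suppose it is all of $\Gamma$. Then some one-parameter subgroup acts trivially on $\operatorname{Ext}^1(E,E)$, and so on $\operatorname{Hom}^*(E,E)$. An autoequivalence conjugates it to a subgroup $\lambda_c$. Now Lemma 4.1 and Corollary 4.4 contradict (1).

So some curve $\gamma(u)$ through $1$ has non-zero Kodaira–Spencer class $\xi\in\operatorname{Ext}^1(E,E)$. The minimal complex over $\mathbb C[[u]]$ computing $\operatorname{Hom}^*(E,\gamma(u)E)$ has differential $u\xi+O(u^2)$. Multiplication by $\xi$ on an exterior algebra is exact. Hence this complex is generically acyclic. ∎

Let $\tilde E$ be a lift of a point object, and let $\Omega$ be its support. Choose a very general $\gamma\in\Gamma$, with translation part $s\in\mathbb T$. By Lemma 6.1 and (1), $\tilde E$ is orthogonal to $\gamma\theta^k\tilde E$ for all $k$. Therefore
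$$\Omega\cap s\theta^k\Omega\quad\text{has no isolated points, for every }k.\tag{3}$$
Call a component of $\Omega$ a *moving curve* if it is a curve meeting an open face.

**Lemma 6.2.** *The moving curves in one face are closures of orbits of a single subtorus. If $\Omega$ contains a vertex, then moreover:*

1. *for each $i$, the highest and the lowest lift of $C_i$ whose interior meets $\Omega$ are contained in $\Omega$;*
2. *$\Omega\cap s\theta^W\Omega$ lies in the top level of $\tilde E$.*

*Proof.* Let $\Omega_1,\Omega_2$ be moving curves in one open face, possibly equal. Unless they are cosets of one subtorus, the quotient map $\Omega_1\times\Omega_2\to\mathbb T$ is dominant. Then $\Omega\cap s\Omega$ meets that face in a non-empty finite set, contrary to (3).

So a moving curve is of one of two kinds. Either it joins two opposite vertices of its hexagon, or it joins interior points of two opposite edges over some $C_i$. In the second case it lies over a fibre of $p_i$.

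(1) Suppose that $\Omega$ meets the interior of a lift $C$ of $C_i$ at a point $z$, but does not contain $C$. Then $z$ lies on a chain of moving curves of the second kind. Since $\Omega$ is connected and contains a vertex, this chain meets a lift of $C_i$ contained in $\Omega$. Successive edges met by the chain differ in height by $\pm(c_j-c_k)$, so $c_j\ne c_k$. Thus each lift of $C_i$ has an upper and a lower adjacent face.

Assume that $C$ is the highest lift whose interior meets $\Omega$. Near $z$, the set $\Omega$ is then a curve in the lower face. Let $C'$ be the lowest lift contained in $\Omega$. Its lower face is not contained in $\Omega$. Choose $l$ with $\theta^lC'=C$. As $s$ is general, $z$ is an isolated point of $\Omega\cap s\theta^l\Omega$. This contradicts (3). The argument for the lowest lift is symmetric.

(2) By (3) and the choice of $s$, a component of the intersection is of one of two types. It is a closed stratum common to both sets, or a moving curve of one set inside a face of the other. A common stratum lies in the top level.

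Suppose that a moving curve of $\Omega$ lies in a face of $s\theta^W\Omega$. All vertices of this hexagon have height at least the top of $\tilde E$. The ends of the curve, together with (1), give two opposite vertices of height at most the top. But the heights of opposite vertices of a hexagon have a constant sum. So all six heights are equal, which forces $c=0$. This is impossible, and the other case is symmetric. ∎

*Proof of Theorem 1.3.* Suppose first that every object in the orbit of $E$ has a vertex in its support. By Lemmas 6.1 and 4.1, we may assume that $E$ has a lift to some $\mathfrak X_c$.

By Lemma 6.2(1), the highest and lowest levels meeting the support are the top and the bottom. They meet it in unions of strata. This remains true after every move, so moves preserve the width.

We now repeat the proof of Theorem 4.3, with $\gamma\theta^W\tilde E$ in place of $\theta^W\tilde E$. Its ingredients hold for the following reasons.

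- The top piece of $\tilde E$ and the bottom piece of $\gamma\tilde E$ are orthogonal, by Lemmas 6.1(2) and 6.2(2).
- No move makes either piece null. Otherwise we would get a point object supported on an edge, contrary to Lemma 6.1(1).
- A move $\Psi$ takes $\gamma\tilde E$ to $\gamma'\tilde\Psi\tilde E$ with $\gamma'\in\Gamma$, by uniqueness of lifts. Its bottom piece has the same support as that of $\tilde\Psi\tilde E$.

So the lift can be made separated, and this time the argument also applies when $W=0$. By $(**)$ we reach a separated lift of width zero. No such lift exists.

We may therefore assume that $\operatorname{supp}E$ contains no vertex. Applying the first part of Lemma 6.2 on $X$ itself, where the proof is the same, shows that the connected support lies in a fibre of some $p_i$ over a smooth point. Say $i=1$.

Over the smooth locus of the nodal cubic $\mathcal E_0$, the surface $X$ is $\mathbb C^*\times\mathcal E_0$. The coordinate of $\mathbb C^*$ acts on the brick $E$ by a scalar $a$. Let $E_0$ be the direct image of $E$ on $\mathcal E_0$. The resolution of the diagonal of the affine line gives
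$$E\cong\mathcal O_a\boxtimes E_0.$$
The complex $E_0$ is perfect, and it is 1-spherical by the Künneth formula.

By Burban and Kreußler [BK], a product of twists along $\mathcal O$ and along the origin takes $E_0$ to a shifted structure sheaf of a smooth point. The corresponding product of $T_1^{\pm1}$ and $L_2^{\pm1}$ does the same for $E$. ∎

The reduction uses that $X$ has only one face. For a reducible fibre, a complex can be supported far from all its translates, and the method then says nothing about it.

**Question 6.3.** What are the autoequivalences and the spherical objects of the reducible totally degenerate abelian surfaces, the analogues of cycles of $n>1$ projective lines?

## References

[AL] R. Anno, T. Logvinenko, *Spherical DG-functors*, J. Eur. Math. Soc. 19 (2017).

[AS] D. Auroux, I. Smith, *Fukaya categories of surfaces, spherical objects and mapping class groups*, Forum Math. Sigma 9 (2021).

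[BBM] M. Bestvina, K.-U. Bux, D. Margalit, *The dimension of the Torelli group*, J. Amer. Math. Soc. 23 (2010).

[Br] J. Bryan, *The Donaldson–Thomas partition function of the banana manifold*, arXiv:1902.08695.

[BD] I. Burban, Yu. Drozd, *Coherent sheaves on singular projective curves with nodal singularities*, arXiv:math/0101140.

[BD2] I. Burban, Yu. Drozd, *Tilting on non-commutative rational projective curves*, Math. Ann. 351 (2011).

[BK] I. Burban, B. Kreußler, *Derived categories of irreducible projective curves of arithmetic genus one*, Compos. Math. 142 (2006).

[Ca] C. Cannizzo, *Categorical mirror symmetry on cohomology for a complex genus 2 curve*, arXiv:1908.04227.

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[HW] W. Hara, M. Wemyss, *Spherical objects in dimensions two and three*, arXiv:2205.11552.

[HM] A. Hatcher, D. Margalit, *Generating the Torelli group*, Enseign. Math. 58 (2012).

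[HLS] D. Hernández Ruipérez, A. C. López Martín, F. Sancho de Salas, *Relative integral functors for singular fibrations and singular partners*, J. Eur. Math. Soc. 11 (2009).

[HT] D. Huybrechts, R. Thomas, *Deformation-obstruction theory for complexes via Atiyah and Kodaira–Spencer classes*, Math. Ann. 346 (2010).

[KS] A. Keating, I. Smith, *Symplectomorphisms and spherical objects in the conifold smoothing*, Compos. Math. 160 (2024); arXiv:2301.10525.

[LU] Y. Lekili, K. Ueda, *On homological mirror symmetry for the complement of a smooth ample divisor in a K3 surface*, arXiv:2111.06541.

[Li] M. Lieblich, *Moduli of complexes on a proper morphism*, J. Algebraic Geom. 15 (2006).

[LO] V. Lunts, D. Orlov, *Uniqueness of enhancement for triangulated categories*, J. Amer. Math. Soc. 23 (2010).

[Me] G. Mess, *The Torelli groups for genus 2 and 3 surfaces*, Topology 31 (1992).

[Mu] D. Mumford, *An analytic construction of degenerating abelian varieties over complete rings*, Compos. Math. 24 (1972).

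[Op] S. Opper, *Spherical objects, transitivity and auto-equivalences of Kodaira cycles via gentle algebras*, J. Eur. Math. Soc.; arXiv:2011.08288.

[Or] D. Orlov, *Derived categories of coherent sheaves on abelian varieties and equivalences between them*, Izv. Math. 66 (2002).

[Po] A. Polishchuk, *Classical Yang–Baxter equation and the $A_\infty$-constraint*, Adv. Math. 168 (2002).

[Ro] R. Rouquier, *Automorphismes, graduations et catégories triangulées*, J. Inst. Math. Jussieu 10 (2011).

[STV] T. Schürg, B. Toën, G. Vezzosi, *Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes*, J. Reine Angew. Math. 702 (2015).

[Se] P. Seidel, *Homological mirror symmetry for the genus two curve*, J. Algebraic Geom. 20 (2011).

[Sh] P. Shimpi, *Simple complexes on a flopped curve*, arXiv:2508.06437.

[Si] N. Sibilla, *A note on mapping class group actions on derived categories*, arXiv:1109.6615.

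[WZ] D. Wu, N. Zhang, *The derived Picard group of Fukaya categories of closed surfaces*, arXiv:2609.37403.
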